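\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\renewcommand{\P}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\title{Existence of isoperimetric regions of every volume\\ under a lower bound on the scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\sc Abstract.} Let $(M,g)$ be a complete Riemannian $n$-manifold, $n\ge2$, and let $k_0\le0$. Suppose that $\Scal_g\ge n(n-1)k_0$ outside a compact set, and that the isoperimetric inequality of the simply connected space form of curvature $k_0$ holds asymptotically at infinity. We prove that $M$ has isoperimetric regions of every volume. In particular, the Ricci bound in the theorem of Mondino and Nardulli can be replaced by its trace, in all dimensions. For $k_0=0$ we also treat continuous metrics, answering a question of Antonelli, Fogagnolo, Nardulli and Pozzetta.

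\medskip
\centerline{\bf AMS subject classification: 49Q10, 53A10, 53C21, 53E20.}

\section{Introduction}

On a closed Riemannian manifold, the direct method produces a region of least perimeter for each prescribed volume. On a non-compact manifold, part of a minimizing sequence can drift to infinity, and existence may fail even when the sectional curvature is positive \cite{AG}. Let $\M^n_k$ be the simply connected space form of curvature $k\le0$, and let $I_k$ be its isoperimetric profile. For manifolds resembling $\M^n_{k_0}$ at infinity, the main known results are these.
\begin{enumerate}
\item Mondino and Nardulli \cite{MN} obtained existence for all volumes when $\Ric\ge(n-1)k_0g$ and $M$ is $C^0$-locally asymptotic to $\M^n_{k_0}$.
\item Antonelli, Fogagnolo and Pozzetta \cite{AFP} weakened the convergence to pointed Gromov--Hausdorff convergence. They need the Ricci bound only outside a compact set.
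\item Asymptotically flat $3$-manifolds with $\Scal\ge0$ have isoperimetric regions of all volumes. This is due to Carlotto, Chodosh and Eichmair \cite[Proposition K.1]{CCE}, building on Y.~Shi \cite{ShiY}.
\item For continuous $3$-dimensional metrics which are $C^0$-locally asymptotic to $\R^3$ and have $\Scal\ge0$ in an approximate sense, Antonelli, Fogagnolo, Nardulli and Pozzetta \cite{AFNP} proved existence along two sequences of volumes, tending to $0$ and to $\infty$. They left the case of an arbitrary volume open.
\item Large volumes are covered by \cite{EM} for asymptotically Schwarzschild manifolds, and by \cite{Cho} for asymptotically hyperbolic $3$-manifolds with $\Scal\ge-6$.
\end{enumerate}
The first two results rest on Bishop--Gromov comparison. The next two rest on inverse mean curvature flow and the Gauss--Bonnet theorem, which confines them to dimension three. Our purpose is to show that a scalar curvature bound suffices in every dimension.

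\begin{thm}\label{main}
Let $(M^n,g)$, $n\ge2$, be a complete connected non-compact Riemannian manifold, and let $k_0\le0$. Assume that
\begin{enumerate}
\item for every $\delta>0$ there is a compact set $K_\delta$ such that
$$\P(E)\ge(1-\delta)I_{k_0}(V(E))\quad\text{whenever }E\subset B(p,1/\delta),\ p\notin K_\delta;$$
\item $\Scal_g\ge n(n-1)k_0$ outside a compact set.
\end{enumerate}
Then $M$ contains an isoperimetric region of volume $v$ for every $v>0$. Moreover, unless $g$ has constant curvature $k_0$ outside a compact set, every minimizing sequence subconverges in $L^1(M)$ to an isoperimetric region.
\end{thm}

The first assumption does not ask for any convergence of the metric at infinity. It holds in the settings above.

\begin{cor}\label{cor}
Let $(M^n,g)$ be complete, connected and non-compact, with $\Scal_g\ge n(n-1)k_0$ outside a compact set. The conclusions of Theorem \ref{main} hold if either
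\begin{enumerate}
\item[(a)] $(M,g,p_j)\to\M^n_{k_0}$ in the pointed $C^0$ topology for every diverging sequence $p_j$, or
\item[(b)] this convergence holds in the pointed Gromov--Hausdorff topology, and $\Ric_g$ is bounded below by some constant.
\end{enumerate}
\end{cor}

This contains the existence statements of \cite{MN} and \cite{AFP}, and that of \cite{CCE} for manifolds without boundary. We make no claim about indecomposability, which \cite{MN} proves when $\Ric\ge0$. As far as we know, for $n\ge4$ existence for all volumes was open even for asymptotically flat manifolds with $\Scal\ge0$.

The core of the paper is a scalar curvature substitute for the comparison theorem of Morgan and Johnson \cite{MJ}.

\begin{thm}\label{comp}
Under the assumptions of Theorem \ref{main}, for every $v>0$ there are $\rho>0$ and a compact set $K$ with the following property. For each $p\notin K$ there is $E\subset B(p,\rho)$ with
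$$V(E)=v,\qquad \P(E)\le I_{k_0}(v).$$
The inequality can be made strict unless all sectional curvatures at $p$ equal $k_0$.
\end{thm}

The closest result in higher dimensions that we know is L.~Cheng's rigidity theorem \cite{Ch2}: if $\Scal\ge n(n-1)k$ and the profile is at least $I_k$ for small volumes, then the curvature is constant. Theorem \ref{comp} instead works at a prescribed volume, with no error term and no control on the curvature. Its proof is stable under uniform convergence, and so it also settles the problem in \cite{AFNP}, in all dimensions.

\begin{thm}\label{cont}
Let $g$ be a complete continuous metric on a connected non-compact $n$-manifold, $n\ge2$, which is $C^0$-locally asymptotic to $\R^n$. Suppose that $g$ is a locally uniform limit of smooth metrics $g_j$ with $\Scal_{g_j}\ge-\epsilon_j$ outside a fixed compact set, where $\epsilon_j\to0$. Then there are isoperimetric regions of every volume.
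\end{thm}

To prove Theorem \ref{comp} we smooth the metric by Ricci flow, as in Bamler's proof \cite{Bam} of Gromov's $C^0$ theorem. We stop at the last time $t$ at which the deviation from constant curvature is as large as a fixed high power of $t$. At that time a perturbed geodesic ball beats the model ball. We then show that returning to time zero costs only a fraction $t^{1/5}$ of this gain. The perturbed spheres are first-order versions of Nardulli's pseudo-bubbles \cite{Nar}. The quantity we follow along them is a higher-dimensional Hawking mass, in the spirit of Bray \cite{Bray}.

Section \ref{prel} collects preliminaries. Section \ref{spheres} deals with metrics of almost constant curvature. The theorems are proved in Section \ref{exist}. Section \ref{ex} contains the proof of Corollary \ref{cor} and some examples.

\section{Notation and preliminaries}\label{prel}

We write $V$ for volume, $\P$ for perimeter and $I_M(v)=\inf\{\P(E):V(E)=v\}$. By scaling we take $k\in[-1,0]$. Let $v_k(r)$ be the volume of a ball of radius $r$ in $\M^n_k$. The function $I_k$ is increasing and concave, hence subadditive, and $I_k(v)\ge I_0(v)=n\omega_n^{1/n}v^{(n-1)/n}$. With $\Rm_k$ the tensor of constant curvature $k$ built from $g$, we put
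$$\cR=\Rm-\Rm_k,\qquad Z=\Ric-(n-1)kg,\qquad S=\tr Z=\Scal-n(n-1)k.$$

\subsection{Cutting sets of finite perimeter}
In this subsection the metric need only be continuous. For concentric balls $B_\rho$ and almost every $\rho$, the coarea formula gives
\begin{equation}\label{slice}
\P(E\cap B_\rho)+\P(E\setminus B_\rho)\le\P(E)+2\tfrac{d}{d\rho}V(E\cap B_\rho).
\end{equation}
The following standard argument localizes isoperimetric inequalities.

\begin{lem}\label{cut}
Let $V(E)\le v$, $\epsilon>0$ and $D=(2+n/\epsilon)v^{1/n}$. Suppose that $\P\ge(1-\delta)I_k(V)$ for the subsets of all balls of radius $D$ centered in $E$. Then $\P(E)\ge(1-\delta-C_n\epsilon)I_k(V(E))$.
\end{lem}
\begin{proof}
Truncating by \eqref{slice}, we may assume that $E$ is bounded. Cover it by finitely many balls $B(y_i,v^{1/n})$ with $y_i\in E$, and treat them in turn. Let $E'$ be what remains of $E$ at step $i$, and let $f(\rho)=V(E'\cap B(y_i,\rho))$. If $f(v^{1/n})=0$, do nothing. Otherwise $f'\le\epsilon f^{(n-1)/n}$ on a subset of $(v^{1/n},D)$ of positive measure, since $f\le v$. At such a radius remove $E_i=E'\cap B(y_i,\rho)$. By \eqref{slice},
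$$\sum\P(E_i)\le\P(E)+2\epsilon\sum V(E_i)^{(n-1)/n}.$$
The claim follows from $I_k\ge I_0$ and subadditivity.
\end{proof}

\subsection{Ricci flow}
We use the following existence theorem of Cheng \cite[Theorems 1.3 and 1.4]{Ch1}. It is based on Perelman's pseudolocality \cite{Per} and extends work of He \cite{He}.

\begin{thm}\label{cheng}
Given $n$ and $\alpha>0$, there are $\delta_1,\epsilon_1>0$ with the following property. Call a relatively compact ball of radius $r$ admissible if $\Scal\ge-r^{-2}$ on it and $\P\ge(1-\delta_1)I_0(V)$ for its subsets.
\begin{enumerate}
\item[(a)] If $M$ is complete and all balls of radius $r$ are admissible, there is a complete smooth Ricci flow on $M\times[0,\epsilon_1r^2]$ starting from $g$.
\item[(b)] If $B(p,r)$ is admissible, there is a smooth Ricci flow on $B(p,r/2)\times[0,\epsilon_1r^2]$ starting from $g$.
\end{enumerate}
In both cases, at time $\tau$ one has $|\Rm|\le\alpha/\tau$, and balls of radius $\rho<\sqrt\tau/\alpha$ have volume at least $(1-\alpha)\omega_n\rho^n$.
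\end{thm}

If $\tilde g$ is a Ricci flow, $\vartheta(0)=0$ and $\vartheta'=e^{-2(n-1)k\tau}$, then $g(\tau)=e^{2(n-1)k\tau}\tilde g(\vartheta(\tau))$ solves
\begin{equation}\label{flow}
\partial_\tau g=-2Z,\qquad\text{and so}\qquad(\partial_\tau-\Delta)S=2|Z|^2+2(n-1)kS.
\end{equation}
A subscript $\tau$ refers to $g(\tau)$. All time intervals are taken shorter than a small dimensional constant.

\begin{df}
A solution of \eqref{flow} is \emph{$\alpha$-controlled} on $U\times[0,T]$ if $|\Rm|+|\cR|\le\alpha/\tau$ and $\inj_\tau\ge\sqrt\tau/\alpha$ there.
\end{df}

This notion is invariant under parabolic rescaling, with $k$ rescaled accordingly. By the injectivity radius estimate of \cite{CGT}, Theorem \ref{cheng} yields $\alpha$-controlled flows for any prescribed $\alpha$, after shortening the time. They live on $M$ in case (a) and on $B(p,r/4)$ in case (b).

We fix a small absolute constant $\eta>0$. \emph{In an exponent, $*$ stands for an absolute multiple of $\eta$, which may grow from line to line.} This happens finitely often, and $\eta$ is chosen so that always $*\le1/100$. Let $L=L(n)\ge10$ be an integer, specified in Section \ref{exist}, and let $\Lambda=3L$.

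Consider a flow which is $\alpha_0$-controlled on a relatively compact ball $B_0(p,\rho)$, $\rho\ge20$, with $S\ge0$ there at time $0$. If $\alpha_0=\alpha_0(n)$ is small, the following facts hold in $B_0(p,\rho/2)$.

\begin{enumerate}
\item[(F1)] We have $|S|\le\eta/\tau$, and $|\nabla^j\Rm|\le C_j\tau^{-1-j/2}$ by W.-X.~Shi's local estimates \cite{ShiW}. Let $\tau<t$. Integrating \eqref{flow} shows that lengths, areas, volumes and norms of tensors of rank at most $4$ in $g(\tau)$ and in $g(t)$ differ by a factor at most $\tau^{-\eta}$. The two connections differ by at most $C\tau^{-1/2-*}$.
\item[(F2)] We have $d_0\le2d_\tau+\sqrt\tau$, and $g(\tau)$-balls are contained in the corresponding $g(0)$-balls. This is the shrinking balls lemma, \cite[Lemma 8.3]{Per} and \cite[Corollary 3.3]{ST}.
\item[(F3)] We have $S\ge-C\tau^\Lambda$. Indeed, the local maximum principle of Lee and Tam \cite[Theorem 1.1]{LT} applies to $-S$. It says the following for a Ricci flow with $\Ric\le\alpha/\tau$. If $f\le\alpha/\tau$ is a subsolution of the heat equation where it is positive, and $f\le0$ on $B_0(y,2)$ at time $0$, then $f(y,\tau)\le\tau^l$ for $l>\alpha+1$ and $\tau\le T_1(n,\alpha,l)$.
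\item[(F4)] If $F\in\{S,Z,\cR\}$, $\mu\le\tau^{1/2+\eta}$ and $B=B_\tau(y,\mu)$, then
$$\sup_B|\nabla^jF|\le C_j\,\mu^{-j}\,V_\tau(B)^{-1}\int_B|F|+C_j\tau^\Lambda.$$
To see this, compare $F$ with its Taylor polynomial of degree $N-1$, in normal coordinates and a radially parallel frame. By (F1) the remainder contributes $C\mu^{N-j}\tau^{-1-N/2}$, which is at most $C\tau^\Lambda$ for large $N$.
\end{enumerate}

The next lemma says that the scalar curvature at time $t$ controls the past of the flow.

\begin{lem}\label{energy}
In this setting, let $\Omega^+\Subset B_0(p,\rho/2)$ be the $t^\eta$-neighborhood of a set $\Omega$ in $g(t)$. Assume $V_t(\Omega^+)\le V_1$, and put
$$e=t^L+\int_{\Omega^+}S_+\,dV_t.$$
There is a function $z$ with $\int_0^t\tau^\eta z^2\,d\tau\le Ce$ such that, at each time $\tau\in(0,t]$,
\begin{gather}
\|S\|_{L^1(\Omega)}+\sqrt\tau\|\nabla S\|_{L^1(\Omega)}\le C\tau^{-*}e,\qquad
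\|Z\|_{L^2(\Omega)}+\sqrt\tau\|\nabla Z\|_{L^2(\Omega)}\le C\tau^{-*}z,\label{Lp}\\
\sup_\Omega|\nabla^jS|\le C_j\tau^{-j-n-1}e,\qquad\sup_\Omega|\nabla^jZ|\le C_j\tau^{-j-n}z.\label{sup}
\end{gather}
If a hypersurface $\Sigma$ satisfies $\int_\Sigma|f|\le C_\Sigma\int_\Omega(|f|+|\nabla f|)$ in $g(t)$ for all $f$, then also
\begin{equation}\label{trace}
\|S\|_{L^1(\Sigma)}\le C\tau^{-1/2-*}e,\qquad\|Z\|_{L^2(\Sigma)}\le C\tau^{-1/4-*}z.
\end{equation}
The constants depend only on $n$, $V_1$ and $C_\Sigma$.
\end{lem}
\begin{proof}
Let $\Omega'$ be the $t^\eta/2$-neighborhood of $\Omega$. Mollifying a Lipschitz cutoff at scale $\sqrt t$ gives a function $0\le\chi\le1$, equal to $1$ on $\Omega'$ and supported in $\Omega^+$, with $|\nabla\chi|+\sqrt t|\nabla^2\chi|\le Ct^{-\eta}$ in $g(t)$. By (F1), $|\nabla\chi|^2+|\Delta\chi|\le C\tau^{-1/2-*}$ in $g(\tau)$. Let $\phi=\chi^{8\Lambda+2}$. Considering separately the points where $\chi\ge\tau^{1/8}$ and those where $\chi<\tau^{1/8}$, we get
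$$|\Delta\phi|\le C\tau^{-7/8}\phi+C\tau^{\Lambda-1}.$$
Let $\beta=C\tau^\Lambda$ be the bound in (F3), and let $y=\int\phi(S+\beta)\,dV_\tau\ge0$. We use \eqref{flow}, $\partial_\tau dV=-S\,dV$, $|S|\le\eta/\tau$ and $|S|\le(S+\beta)+\beta$. They give
$$y'\ge2\int\phi|Z|^2-\Big(\frac\eta\tau+C\tau^{-7/8}\Big)y-C\tau^{\Lambda-3}.$$
Multiplying by $\tau^\eta\exp(8C\tau^{1/8})$ and integrating up to time $t$, we find
$$\tau^\eta\|S\|_{L^1(\Omega')}\le Ce,\qquad\int_0^t\tau^\eta\|Z\|^2_{L^2(\Omega')}\,d\tau\le Ce.$$
Set $z=\|Z\|_{L^2(\Omega')}+\tau^L$. Summing (F4) over a cover of bounded overlap with $\mu=\tau^{1/2+\eta}$ gives \eqref{Lp}. Taking $\mu=\tau$ gives \eqref{sup}. For \eqref{trace}, apply the trace inequality to $S$ and to $|Z|^2$, and use (F1) and \eqref{Lp}.
\end{proof}

By the Cauchy--Schwarz inequality, the function $z$ satisfies
\begin{equation}\label{CS}
\int_0^t\tau^{-b-*}z\,d\tau\le Ct^{1/2-b-*}\sqrt e\quad(b=0,\tfrac14),\qquad
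\int_\tau^t\tau'^{-1/2-*}z\,d\tau'\le C\tau^{-*}\sqrt e.
\end{equation}
For a smooth domain $D\subset\Omega$ with unit normal $\nu_\tau$ we have
\begin{equation}\label{var}
\frac d{d\tau}V_\tau(D)=-\int_DS,\qquad\frac d{d\tau}\P_\tau(D)=-\int_{\partial D}\big(S-Z(\nu_\tau,\nu_\tau)\big).
\end{equation}
Hence, if $\partial D$ satisfies the trace inequality,
\begin{equation}\label{crude}
|V_0(D)-V_t(D)|\le Ct^{1-*}e,\qquad|\P_0(D)-\P_t(D)|\le C\sqrt e.
\end{equation}

\section{An isoperimetric comparison for metrics of almost constant curvature}\label{spheres}

In this section $m=n-1\ge2$ and $J=200n+10$. We write $\sigma$ for the round metric on $\mathbb S^m$, $\langle\cdot\rangle$ for the mean with respect to $\sigma$, and $\cL=-\Delta_\sigma-m$. The metric of $\M^n_k$ is $d\rho^2+\sn^2(\rho)\sigma$, and $\cs=\sn'$.

\begin{pro}\label{smooth}
Given $n\ge3$ and $R>0$, there are $\lambda_0,c,C>0$ with the following property. Let $\lambda\le\lambda_0$ and $\inj(x)>R+\sqrt\lambda$. Suppose that on $B(x,R+\sqrt\lambda)$
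\begin{equation}\label{small}
|\nabla^j\cR|\le\lambda,\quad|\nabla^jZ|\le\lambda^{5/4},\quad|\nabla^jS|\le\lambda^2\quad(j\le J),\qquad S\ge-\lambda^3.
\end{equation}
Then there are a number $G\ge0$ and a continuous family of smooth domains $E_r$, $0<r\le R+\lambda^{9/10}$, with boundaries $\Sigma_r$ and $V(E_r)=v_k(r)+O(\lambda)$, such that for $|r-R|\le\lambda^{9/10}$ the following hold.
\begin{enumerate}
\item[(i)] $\P(E_r)\le I_k(V(E_r))-cG+C\lambda^{29/10}$.
\item[(ii)] $G\ge c\int_{B(x,R)}(R-d(x,\cdot))S_+\,dV-C\lambda^3$.
\item[(iii)] If $\sup_{B(x,R)}|\cR|\ge\lambda^{11/10}$, then $G\ge\lambda^{5/2}$.
\item[(iv)] There is a Lipschitz vector field $X$ on $E_r$, smooth away from $x$, with $|X|+|\nabla X|\le C$. On each $\Sigma_\rho$, $R/2\le\rho\le r$, it equals the outer normal times a constant $a(\rho)\ge c$. Moreover $\frac12L_Xg=\psi g+B$, where $|\psi|\le C$ and, for every continuous $f$,
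$$\int_{E_r}|B||f|\le C\big(\sqrt{G|\log\lambda|}+\lambda^{19/10}\big)\Big(\|f\|_{L^2(E_r)}+\sup_{R/2\le\rho\le r}\|f\|_{L^2(\Sigma_\rho)}\Big).$$
\end{enumerate}
\end{pro}

The following classical computation takes the place of the Gauss--Bonnet theorem.

\begin{lem}\label{EH}
Let $\|h\|_{C^4(\mathbb S^m)}\le\lambda$ be small, and let $\sigma+h$ have volume $a^m|\mathbb S^m|$. There is $\varphi$, containing only spherical harmonics of degree at least $2$, such that $D\Scal_\sigma(h)=\mathrm{const}+2(m-1)\cL\varphi$. The mean scalar curvature of $\sigma+h$ is at most
$$m(m-1)a^{-2}+(m-1)(m-2)\langle\varphi\cL\varphi\rangle+C\lambda^3.$$
\end{lem}
\begin{proof}
Write $h=h^{TT}+L_Y\sigma+2(\varphi+\mathrm{const})\sigma$, with $h^{TT}$ trace-free and divergence-free. First harmonics are not needed in $\varphi$, since their multiples of $\sigma$ are Lie derivatives. This gives the formula for $D\Scal_\sigma$.

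For $m=2$ the inequality is Gauss--Bonnet. For $m\ge3$, the round metric is a critical point of $V^{(2-m)/m}\int\Scal$. The Hessian vanishes on Lie derivatives and on $\sigma$. It has no cross terms between $h^{TT}$ and $\varphi\sigma$, and on $h^{TT}$ it is a negative multiple of $\int(|\nabla h^{TT}|^2+2|h^{TT}|^2)$; see \cite[Theorem 4.60]{Bes}. The conformal contribution is found by expanding
$$\int\Scal_{e^{2\varphi}\sigma}\,dV=\int e^{(m-2)\varphi}\big(m(m-1)+(m-1)(m-2)|\nabla\varphi|^2\big)\,dV_\sigma.$$
Taylor's formula concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
By the Jacobi equation, in normal coordinates at $x$ the metric is $C\lambda$-close in $C^J$ to the model. In polar coordinates, $g=d\rho^2+\sn^2(\rho)(\sigma+h_\rho)$ with $h=O(\lambda)$. Here a bound $O(\lambda^i\rho^j)$ includes derivatives in $\rho\partial_\rho$ and along $\mathbb S^m$. Each step below loses a bounded number of them, far fewer than $J$.

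\medskip\noindent\emph{STEP 1: the leaves.}
Write the mean curvature of the geodesic spheres as $m\cs/\sn+\xi$. Linearizing the identity $\Scal=\Scal_\Sigma-2\partial_\rho H-H^2-|\II|^2$ and using $S=O(\lambda^2)$, we get
$$2\partial_\rho\xi+2(m+1)\frac\cs\sn\,\xi=\sn^{-2}D\Scal_\sigma(h)+O(\lambda^2\rho^{-2}).$$
By Lemma \ref{EH}, $D\Scal_\sigma(h)$ has no component of degree one. So the component $\xi_1$ of degree one satisfies $\partial_\rho(\sn^{m+1}\xi_1)=O(\lambda^2\rho^{m-1})$, and $\xi_1=O(\lambda^2/\rho)$.

Let $w(r,\cdot)$ have only components of degree at least $2$, and solve $\cL w=-\sn^2(r)\,\xi_{\ge2}(r,\cdot)$. Then $w=O(\lambda r)$. Set $\Sigma_r=\{\rho=r+w(r,\theta)\}$, and let $E_r$ be its inside. These hypersurfaces form a foliation, with normal speed
$$N=1+u+O(\lambda^2),\qquad u=\partial_rw.$$
Their mean curvature is $m\cs/\sn+\xi+\sn^{-2}\cL w+O(\lambda^2/r)$. Denoting means over $\Sigma_r$ by a bar, we therefore have
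$$H=\bar H(r)+b,\qquad b=O(\lambda^2/r).$$
Let $A=a^m|\mathbb S^m|$ be the area of $\Sigma_r$, and let $V=V(E_r)$. Since $b$ has mean zero,
\begin{equation}\label{AV}
V'=A\bar N,\qquad a'=a\bar H\bar N/m+O(\lambda^3).
\end{equation}

\medskip\noindent\emph{STEP 2: the evolution of $\bar H$.}
A dot denotes differentiation along $N\nu$, and $\II^\circ$ is the trace-free part of $\II$. The Jacobi and Gauss equations give
\begin{equation}\label{jac}
\frac{\dot H}N=-\frac{\Delta N}N+\frac12\Scal_\Sigma-\frac{m(m+1)}2k-\frac S2-\frac{m+1}{2m}H^2-\frac12|\II^\circ|^2.
\end{equation}
Here $\dot H=\bar H'+\dot b$, with $\bar H'=-m/\sn^2+O(\lambda r^{-2})$ and $\dot b=O(\lambda^2r^{-2})$. Differentiating $\int_{\Sigma_r}b=0$ shows that $\dot b$ has mean $O(\lambda^3r^{-2})$.

Apply Lemma \ref{EH} to the induced metric divided by $\sn^2(r)$. To first order, \eqref{jac} reads $\cL u+(m-1)\cL\varphi=\mathrm{const}+O(\lambda^2)$. Thus $\varphi=-u/(m-1)+O(\lambda^2)$, and
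$$\overline{\Scal_\Sigma}\le\frac{m(m-1)}{a^2}+\frac{m-2}{m-1}\,\frac{\langle u\cL u\rangle}{\sn^2}+C\lambda^3r^{-2}.$$
We now average \eqref{jac}. Up to errors $O(\lambda^3r^{-2})$:
\begin{itemize}
\item the left side has mean $\bar H'/\bar N-m\langle u^2\rangle/\sn^2$;
\item $-\Delta N/N$ has mean $-\langle|\nabla u|^2\rangle/\sn^2$;
\item $H^2$ has mean $\bar H^2$.
\end{itemize}
The terms in $u$ thus contribute to $\bar H'/\bar N$ at most
$$\Big(-1+\frac{m-2}{2(m-1)}\Big)\frac{\langle u\cL u\rangle}{\sn^2}=-\frac m{2(m-1)}\frac{\langle u\cL u\rangle}{\sn^2}\le-\frac{\langle|\nabla u|^2\rangle}{4\sn^2}.$$
The last inequality holds because $u$ only involves eigenvalues at least $2(m+1)$. Put $q=S_++|\II^\circ|^2+\frac12|\nabla^\Sigma N|^2$. Since $S\ge-\lambda^3$, we have proved
\begin{equation}\label{Hprime}
\frac{\bar H'}{\bar N}\le\frac{m(m-1)}{2a^2}-\frac{m(m+1)}2k-\frac{m+1}{2m}\bar H^2-\frac{\bar q}2+C\lambda^3r^{-2}.
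\end{equation}

\medskip\noindent\emph{STEP 3: proof of (i) and (ii).}
Define
$$Q(r)=\int_{\Sigma_r}q,\qquad G=\int_0^R(R-\rho)Q(\rho)\,d\rho,\qquad
\mathfrak m=a^{m-1}\Big(1-ka^2-\frac{a^2\bar H^2}{m^2}\Big).$$
Note that $0\le Q\le C\lambda^2$. By \eqref{AV} and \eqref{Hprime},
$$\mathfrak m'\ge m^{-2}a^{m+1}\bar H\bar N\bar q-C\lambda^3r^{m-2}\ge cQ-C\lambda^3.$$
Since $\mathfrak m\to0$ as $r\to0$, it follows that $\mathfrak m(r)\ge c\int_0^rQ-C\lambda^3$.

The model sphere of area $A$ has mean curvature $\hat H=m\sqrt{1-ka^2}/a$, and $\hat H^2-\bar H^2=m^2\mathfrak m\,a^{-m-1}$. Therefore
$$\big(V-I_k^{-1}(A)\big)'=\frac{m^2A\bar N}{a^{m+1}\hat H(\hat H+\bar H)}\,\mathfrak m+O(\lambda^3)\ge cr\int_0^rQ-C\lambda^3,$$
because the coefficient of $\mathfrak m$ is comparable to $r$. For $|r-R|\le\lambda^{9/10}$, integration yields
$$I_k(V)-A\ge c\int_0^r(r-\rho)Q\,d\rho-C\lambda^3\ge cG-C\lambda^{29/10}.$$
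This is (i). Statement (ii) follows from $q\ge S_+$, $|S|\le\lambda^2$ and $d(x,\cdot)=\rho+O(\lambda)$ on $\Sigma_\rho$.

\medskip\noindent\emph{STEP 4: proof of (iii).}
Suppose that $G<\lambda^{5/2}$. The Riccati equation gives $\partial_\rho(\sn^2\xi)=-\sn^2Z(\partial_\rho,\partial_\rho)+O(\lambda^2)$. Hence $\xi=O(\lambda^{5/4}/\rho)$ and $w=O(\lambda^{5/4}\rho)$.

Let $Y=\sn(\rho)\partial_\rho$ and $\Theta=\nabla Y-\cs\,\mathrm{Id}$. The tensor $\Theta$ is smooth, and bounded in $C^{J-2}$. It equals $\sn$ times the difference between the shape operator of the geodesic sphere and $(\cs/\sn)\,\mathrm{Id}$. So $|\Theta|\le C(\rho|\II^\circ|+\lambda^{5/4})$, where $\II^\circ$ is taken at the corresponding point of $\Sigma_\rho$. It follows that
$$\int_{B(x,R)}(R-\rho)|\Theta|^2\le C\lambda^{5/2}.$$
Let $\mu=\lambda^{1/(100n)}$. Each point of $B(x,R)$ is within $2\mu$ of the center of a ball of radius $\mu$ contained in $B(x,R-\mu)$. Comparing $\Theta$ with its Taylor polynomial there, we get
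$$\|\Theta\|_{C^2(B(x,R))}\le C\mu^{-2-(n+1)/2}\lambda^{5/4}+C\mu^{J-4}\le C\lambda^{6/5}.$$
Regard $\cR$ as a $2$-form with values in $\Lambda^2$. The Ricci identity gives $\iota_Y\cR=\pm d^\nabla\Theta$. The Bianchi identity $d^\nabla\cR=0$ then gives
$$|\nabla_Y\cR+2\cs\,\cR|\le|d^\nabla(\iota_Y\cR)|+C|\Theta||\cR|\le C\lambda^{6/5}.$$
Thus $|\nabla_{\partial_\rho}(\sn^2\cR)|\le C\lambda^{6/5}\sn$. Integrating from $x$, we obtain $|\cR|\le C\lambda^{6/5}$ on $B(x,R)$. For small $\lambda$ this proves (iii).

\medskip\noindent\emph{STEP 5: proof of (iv).}
Put $X=a\nu$ and $\psi=a\bar H/m$. Tangential derivatives of $X$ are given by $a\,\II$, while $\nabla_\nu X=(a'/N)\nu-a\nabla^\Sigma\log N$. By \eqref{AV}, on $\Sigma_\rho$ we have
$$|B|\le C\big(\rho|\II^\circ|+\rho|\nabla^\Sigma N|+|N-\bar N|+\lambda^2\big).$$
The Poincar\'e inequality on $\Sigma_\rho$ gives $\|B\|^2_{L^2(\Sigma_\rho)}\le C(Q(\rho)+\lambda^4)\le C\lambda^2$. Hence $\|B\|_{L^2(E_{R/2})}\le C(\sqrt G+\lambda^2)$. Applying Cauchy--Schwarz with the weight $R-\rho$ on $[R/2,R-\lambda^{9/10}]$, and the bound $C\lambda$ on the remaining interval, we also find
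$$\int_{R/2}^r\|B\|_{L^2(\Sigma_\rho)}\,d\rho\le C\sqrt{G|\log\lambda|}+C\lambda^{19/10}.$$
These two estimates imply (iv).
\end{proof}

\section{Existence of isoperimetric regions}\label{exist}

\subsection{From a positive time to the initial metric}
Let $n\ge3$ and $L=100(J+2n+3)$. Given $R$ and a flow on $[0,2t_*]$, say that $x$ is \emph{active} at a time $\tau\in(0,2t_*]$ if
$$\int_{B_\tau(x,R)}(R-d_\tau(x,\cdot))S_+\,dV_\tau\ge\tau^L\qquad\text{or}\qquad\sup_{B_\tau(x,R)}|\cR|\ge\tau^{2L/5}.$$
Let $t(x)$ be the last time at which $x$ is active, with $t(x)=0$ if there is none. Both quantities above are continuous in $(x,\tau)$, so $t(\cdot)$ is well defined and upper semicontinuous.

\begin{pro}\label{key}
Given $n\ge3$ and $R>0$, there are $t_0,c>0$ with the following property. Let $t_*\le t_0$, and let $g(\tau)$ be $\alpha_0$-controlled on $B_0(p,4R+20)\times[0,2t_*]$, with $S\ge0$ at time $0$. Suppose that on $B_0(p,2R+10)$
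\begin{equation}\label{late}
|\cR|\le t_*^{2L}\quad\text{for }\tau\in[t_*,2t_*],\qquad\inj_{t_*}\ge R+2.
\end{equation}
Then there is $E\subset B_0(p,2R+10)$ with
$$V_0(E)=v_k(R),\qquad\P_0(E)\le I_k(v_k(R))-c\,t(p)^L.$$
\end{pro}

\begin{proof}
We decrease $t_0$ whenever needed. By (F2), all the balls used below lie in $B_0(p,2R+10)$.

\medskip\noindent\emph{STEP 1: choice of the center.}
By \eqref{late}, $t(\cdot)<t_*$ on the closure of $B_0(p,2)$. Fix $C_1$ with $1+24/C_1<2^\eta$. Let $x$ maximize $C_1t(x)^\eta-d_0(p,x)$ on that closed ball. Then $t(x)\ge t(p)$ and $d_0(p,x)\le1$. Moreover, for $d_0(x,x')\le1$,
\begin{equation}\label{pick}
t(x')^\eta\le t(x)^\eta+d_0(x,x')/C_1.
\end{equation}

\medskip\noindent\emph{STEP 2: smallness of the curvature.}
Let $t>0$ be any time in $[t(x),t_*]$, and put $s=t^\eta$ and $\lambda=t^{39L/100}$. We claim that $g(t)$ satisfies \eqref{small} on $B_t(x,R+5s)$.

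If $d_{2t}(x,x')\le11s$, then $d_0(x,x')\le24s$ by (F2). So $x'$ is not active at time $2t$, by \eqref{pick}. In particular $|\cR|\le1$ on $B_{2t}(x,R)$. By Bishop--Gromov, a maximal $s/2$-separated set of such points $x'$ has bounded cardinality. The balls $B_{2t}(x',R-s/2)$ centered at this set cover $B_{2t}(x,R+10s)$. Hence, at time $2t$, the latter ball has bounded volume, and on it
$$|\cR|\le Ct^{2L/5},\qquad\int S_+\le Ct^{L-\eta}.$$
We apply Lemma \ref{energy} with final time $2t$ to $\Omega=B_{2t}(x,R+8s)$. Thus
\begin{equation}\label{ebound}
e\le Ct^{L-\eta}.
\end{equation}
By \eqref{sup},
$$\sup_\Omega|\nabla^jS(t)|\le Ct^{L-j-n-2},\qquad\int_t^{2t}\sup_\Omega|\nabla^jZ|\,d\tau\le Ct^{L/2-j-n}.$$
So $g(t)$ and $g(2t)$ agree on $\Omega$ up to a factor $1+t$, and $B_t(x,R+7s)\subset\Omega$.

Next, $|\partial_\tau\cR|+|\partial_\tau Z|\le C(|\nabla^2Z|+|Z|/\tau)$. We integrate this from time $2t$ for $\cR$. For $Z$ we integrate it from a time in $[t,2t]$ at which $\sup_\Omega|Z|$ is at most its mean. At time $t$ we obtain $|\cR|\le Ct^{2L/5}$ and $|Z|\le Ct^{L/2-n-2}$ on $\Omega$. By (F4) with $\mu=t$, each derivative costs a factor $t^{-1}$. The claim now follows from the choice of $L$ and from (F3).

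\medskip\noindent\emph{STEP 3: for these times, $\inj_t(x)>R+s$.}
By Step 2, for each $\tau\in[t,t_*]$ we have $|Z|\le\tau^2$ on $B_\tau(x,R+5\tau^\eta)$, and the sectional curvature there is at most $\tau^2$. A geodesic loop at $x$ of length at most $2R+4\tau^\eta$ stays in this ball and has no conjugate points. By the implicit function theorem it persists as $\tau$ varies. By the first variation formula its length satisfies $|\ell'|\le\tau^2\ell$.

If $\inj_t(x)\le R+s$, Klingenberg's lemma gives a geodesic loop at $x$ of length at most $2R+2s$. As long as it is continued, its length is at most $(2R+2s)e^{\tau^3}<2R+4\tau^\eta$, and it stays bounded away from zero. So it continues up to time $t_*$. This contradicts \eqref{late}.

If $t(x)=0$, we let $t\to0$ in Steps 2 and 3. Then $B_0(x,R)$ is isometric to the model ball, and it serves as $E$, because $t(p)=0$. From now on we assume $t(x)>0$ and take $t=t(x)$.

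\medskip\noindent\emph{STEP 4: the competitor.}
Proposition \ref{smooth} applies to $g(t)$. The point $x$ is active at time $t$, and $t^{2L/5}\ge\lambda^{11/10}$, $\lambda^{5/2}\ge t^L$, $\lambda^{29/10}\le t^{L+1}$. So (ii) and (iii) give
\begin{equation}\label{Glow}
G\ge ct^L.
\end{equation}
The divergence theorem for $fX$ gives a uniform trace inequality on the hypersurfaces $\Sigma_\rho$, $\rho\ge R/2$. The metrics $g(t)$ and $g(2t)$ are uniformly equivalent, so \eqref{trace} holds on these hypersurfaces.

By \eqref{var}, \eqref{Lp} and \eqref{ebound}, $|V_0(E_r)-V_t(E_r)|\le Ct^{L+1/2}$. By continuity there is $r$, with $|r-R|\le\lambda^{9/10}$, such that $E=E_r$ has $V_0(E)=v_k(R)$. By (i) and \eqref{Glow},
\begin{equation}\label{gain}
\P_t(E)\le I_k(v_k(R))-cG.
\end{equation}

\medskip\noindent\emph{STEP 5: return to time zero.}
It remains to prove that
\begin{equation}\label{loss}
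|\P_0(E)-\P_t(E)|\le Ct^{1/5}G.
\end{equation}
Indeed, \eqref{Glow}, \eqref{gain} and \eqref{loss} imply the proposition.

Let $\Sigma=\partial E$. The tensor $\cT=Z-\frac12Sg$ is divergence-free in $g(\tau)$. Put $K=g(\tau)-g(t)=2\int_\tau^tZ\,d\tau'$. By (iv),
$$\tfrac12L_Xg(\tau)=\psi g(\tau)+B-\psi K+\tfrac12L_XK.$$
The divergence theorem in $g(\tau)$ therefore gives the Pohozaev-type identity
$$\int_\Sigma\cT(X,\nu_\tau)=\int_E\Big(\big(1-\tfrac n2\big)\psi S+g(\tau)\big(\cT,\,B-\psi K+\tfrac12L_XK\big)\Big).$$
On $\Sigma$ we have $X=a\nu_t$ with $a$ constant, and hence
$$S-Z(\nu_\tau,\nu_\tau)=\tfrac12S-a^{-1}\cT(X,\nu_\tau)+\cT(\nu_t-\nu_\tau,\nu_\tau).$$
Insert these in \eqref{var}, and use (F1) to measure everything in $g(t)$. This yields
\begin{equation}\label{dP}
\Big|\frac d{d\tau}\P_\tau(E)\Big|\le C\tau^{-*}\Big[\int_\Sigma|S|+\int_E|S|+\int_\Sigma|Z||\nu_t-\nu_\tau|+\int_E|Z|\big(|K|+|L_XK|\big)+\int_E|Z||B|\Big].
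\end{equation}
We integrate over $\tau\in(0,t)$, one term at a time.
\begin{itemize}
\item By \eqref{Lp} and \eqref{trace}, the first two terms contribute at most $Ct^{1/2-*}e$.
\item We have $|\partial_\tau\nu_\tau|\le C\tau^{-*}|Z|$. By \eqref{trace} and \eqref{CS}, the third term contributes at most
$$C\Big(\int_0^t\tau^{-1/4-*}z\,d\tau\Big)^2\le Ct^{1/2-*}e.$$
\item By (F1) and $|X|+|\nabla X|\le C$ in $g(t)$, we have $|L_XZ|\le C\tau^{-*}(|\nabla Z|+\tau^{-1/2}|Z|)$. So \eqref{Lp} and \eqref{CS} give
$$\|K\|_{L^2(E)}+\|L_XK\|_{L^2(E)}\le C\int_\tau^t\tau'^{-1/2-*}z\,d\tau'\le C\tau^{-*}\sqrt e.$$
The fourth term thus contributes at most $C\sqrt e\int_0^t\tau^{-*}z\,d\tau\le Ct^{1/2-*}e$.
\item By (iv), \eqref{Lp}, \eqref{trace} and \eqref{CS}, the last term contributes at most
$$C\big(\sqrt{G|\log t|}+\lambda^{19/10}\big)\,t^{1/4-*}\sqrt e.$$
\end{itemize}
By \eqref{ebound} and \eqref{Glow}, $e\le Ct^{-\eta}G$ and $\lambda^{19/10}\le C\sqrt G$. This proves \eqref{loss}.
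\end{proof}

\subsection{Proof of Theorem \ref{comp}}
We use Proposition \ref{key} twice. At a small scale \eqref{late} is automatic, and the proposition forces the flow to be close to the model. This gives \eqref{late} at the scale we want.

For $n\ge3$, let $t_1=t_0(n,1)$ and $\alpha_*=\min\{\alpha_0,\,t_1^{2L+1}\}$. An $\alpha_*$-controlled flow then satisfies \eqref{late} with $R=1$ and $t_*=t_1$.

\begin{pro}\label{local}
Given $n\ge2$ and $R,T>0$, there is $\delta>0$ with the following property. Let $k\in[-1,0]$ and $U=B(p,1/\delta)\Subset M$. Suppose that $S\ge0$ on $U$ and that $\P\ge(1-\delta)I_k(V)$ for the subsets of $U$. If $n\ge3$, suppose also that $g$ has an $\alpha_*$-controlled flow on $U\times[0,T]$. Then there is $E\subset B(p,2R+10)$ with $V(E)=v_k(R)$ and $\P(E)\le I_k(v_k(R))$. The inequality can be made strict if $\cR(p)\ne0$.
\end{pro}

\begin{proof}
Let $n=2$. The isoperimetric assumption gives $V(B(p,\rho))\ge v_k((1-\delta)\rho)$, so some ball $B(p,\rho)$ with $\rho\le2R$ has volume $v_k(R)$. Since $\Ric\ge kg$ on this ball, its perimeter is at most $I_k(v_k(R))$, with equality only if it is isometric to the model ball \cite[Theorem 3.5]{MJ}.

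Let $n\ge3$, and suppose that there are counterexamples $(U_i,g_i,p_i)$ with $\delta_i\to0$ and $k_i\to k$.

\medskip\noindent\emph{STEP 1: the small scale.}
Rescale lengths by the fixed factor $r^{-1}$, where $r^2=\min\{1,T/(2t_1)\}$. Apply Proposition \ref{key} to the rescaled flow, with $R=1$ and $t_*=t_1$, at any point $y\in B_0(p_i,1/(2\delta_i))$. Comparing its conclusion with the isoperimetric assumption gives $t(y)^L\le C\delta_i$. The point $y$ is not active after time $t(y)$. In the original scale this means that
\begin{equation}\label{decay}
|\cR|\le C\tau\quad\text{on }B_0(p_i,1/(2\delta_i))\times[\tau_i,T'],
\end{equation}
where $T'=2t_1r^2$ and $\tau_i\to0$.

\medskip\noindent\emph{STEP 2: the limit flow.}
Take any points $y_i\in B_0(p_i,2R+10)$. By (F2) and Hamilton's compactness theorem \cite{Ham}, the flows based at $y_i$ subconverge smoothly to a complete flow $(M_\infty,g_\infty(\tau))$, $\tau\in(0,T')$. By \eqref{decay} it satisfies $|\cR|\le C\tau$. Constant curvature $k$ is a stationary solution of the evolution equation for $\Rm$. So $(\partial_\tau-\Delta)|\cR|^2\le C|\cR|^2$, and the maximum principle gives $\cR\equiv0$. Thus the limit flow is static, of constant curvature $k$.

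Let $D\Subset M_\infty$ be a smooth domain, and let $D_i\subset U_i$ be its images. Fix a small $t>0$, and apply Lemma \ref{energy} with $\Omega=D_i$. Then $e\to t^L$ as $i\to\infty$. By \eqref{crude}, for large $i$,
$$|V_0(D_i)-V(D)|+|\P_0(D_i)-\P(D)|\le C_Dt.$$
Letting $i\to\infty$ and then $t\to0$, the isoperimetric assumption gives $\P(D)\ge I_k(V(D))$. Hence balls of radius $\rho$ in $M_\infty$ have volume at least $v_k(\rho)$. By the equality case of Bishop's inequality, $M_\infty=\M^n_k$.

\medskip\noindent\emph{STEP 3: the scale $R$.}
Fix $t_*=\min\{t_0(n,R),T'/3\}$. The points $y_i$ were arbitrary, and the injectivity radius is continuous under smooth convergence. So \eqref{late} holds for large $i$, and Proposition \ref{key} provides the set $E$. If $\cR(p_i)\ne0$ at time $0$, then $p_i$ is active at all small times. Then $t(p_i)>0$ and the inequality is strict. This contradicts the choice of the sequence.
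\end{proof}

We can now prove Theorem \ref{comp}. By scaling, $k_0\in\{0,-1\}$. The scalar curvature of $M$ is bounded below. For small $r$, all balls of radius $r$ are admissible in the sense of Theorem \ref{cheng}. Outside a compact set this follows from assumption 1 and $I_{k_0}\ge I_0$, and on a compact set it follows from smoothness. So, for $n\ge3$, there is an $\alpha_*$-controlled flow on $M\times[0,T]$ for some $T>0$. Choose $R$ with $v_{k_0}(R)=v$. Proposition \ref{local} then applies at every point outside a large compact set. \qed

\subsection{Proof of Theorem \ref{main}}
The splitting of a minimizing sequence used here goes back to Ritor\'e and Rosales \cite{RR}. Replacing the diverging part by a distant competitor is the strategy of \cite{MN}. We arrange the argument so that it also applies to continuous metrics. It uses only assumption 1 and the following consequence of Theorem \ref{comp}, where $k=k_0$:
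\begin{equation}\label{far}
\begin{gathered}\text{for each $v'>0$, outside each compact set there is a bounded set $E$}\\ \text{with $V(E)=v'$ and $\P(E)\le I_k(v')$.}\end{gathered}
\end{equation}

Fix $v>0$, and let $B_\rho$ be the balls around a fixed point. By assumption 1 and Lemma \ref{cut},
\begin{equation}\label{ext}
\P(E)\ge(1-o(1))I_k(V(E))\quad\text{as $\rho\to\infty$, uniformly for }E\subset M\setminus B_\rho,\ V(E)\le v.
\end{equation}
Let $\Omega_j$ be a minimizing sequence. Passing to a subsequence, it converges in $L^1_{loc}$ to a set $\Omega$. Put $v_\infty=v-V(\Omega)$. By \eqref{slice}, we can cut $\Omega_j$ at a radius in $(\rho,\rho+1)$ at a cost of at most $2V(\Omega_j\cap B_{\rho+1}\setminus B_\rho)$. Apply \eqref{ext} to the outer part, and lower semicontinuity in $B_\rho$ to the inner part. Letting $j\to\infty$ and then $\rho\to\infty$, we obtain
\begin{equation}\label{split}
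I_M(v)\ge\P(\Omega)+I_k(v_\infty).
\end{equation}
If $v_\infty=0$, then $\Omega$ is isoperimetric and $\Omega_j\to\Omega$ in $L^1(M)$.

Suppose that $v_\infty>0$. We first show that $\Omega$ is bounded. Let $f(\rho)=V(\Omega\setminus B_\rho)$. Adding to $\Omega\cap B_\rho$ a distant set from \eqref{far}, we find
$$I_M(v)\le\P(\Omega\cap B_\rho)+I_k(v_\infty+f(\rho)).$$
The function $I_k$ is Lipschitz on $[v_\infty,v]$, so \eqref{split} gives $\P(\Omega)\le\P(\Omega\cap B_\rho)+Cf(\rho)$. By \eqref{slice} and \eqref{ext}, for almost every large $\rho$,
$$cf^{(n-1)/n}\le\P(\Omega\setminus B_\rho)\le-2f'+Cf.$$
Since $f\to0$, this forces $(f^{1/n})'\le-c'<0$ for large $\rho$ while $f>0$. Hence $f$ vanishes for large $\rho$.

Now take a set $E$ of volume $v_\infty$ from \eqref{far}, at positive distance from $\Omega$. Then $V(\Omega\cup E)=v$, and
$$\P(\Omega\cup E)\le\P(\Omega)+I_k(v_\infty)\le I_M(v).$$
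So $\Omega\cup E$ is isoperimetric.

Finally, suppose that $\cR\ne0$ along a diverging sequence of points. Then Theorem \ref{comp} makes the first inequality strict, which is absurd. In that case $v_\infty=0$ for every minimizing sequence. \qed

\subsection{Proof of Theorem \ref{cont}}
The $C^0$ asymptotics give assumption 1 with $k_0=0$, so it is enough to prove \eqref{far}. Write $v'=v_0(R)$ and $k_j=-\epsilon_j/(n(n-1))$.

For $n\ge3$, let $T=T(n)$ be such that Theorem \ref{cheng}(b) yields an $\alpha_*$-controlled flow on $B(p,r/4)\times[0,T]$ whenever $r\ge1$ and $B(p,r)$ is admissible. Let $\delta<1$ be given by Proposition \ref{local}. Take $p$ far out, and then $j$ large. The ball $B(p,4/\delta)$ for $g_j$ is then as close as we wish to a Euclidean ball in the bi-Lipschitz sense, and it is admissible. Also $I_{k_j}/I_0\to1$ uniformly for bounded volumes.

Proposition \ref{local} therefore applies to $g_j$ with $k=k_j$. It gives sets $E_j$ in a fixed compact neighborhood of $p$, of diameter bounded in terms of $R$. Their $g_j$-volumes are $v_{k_j}(R)\to v'$, and their $g_j$-perimeters are at most $I_{k_j}(v_{k_j}(R))\to I_0(v')$. Since $g_j\to g$ uniformly there, a subsequence converges in $L^1$ to a set $E$ with $V(E)=v'$ and $\P(E)\le I_0(v')$. This proves \eqref{far}. \qed

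\section{Manifolds satisfying the assumptions of Theorem \ref{main}}\label{ex}

\subsection{Proof of Corollary \ref{cor}}
We have to check assumption 1. In case (a), distant balls of a fixed radius are $(1+o(1))$-bi-Lipschitz to subsets of $\M^n_{k_0}$, and the assumption follows at once.

In case (b), suppose that there are $\delta>0$, $p_j\to\infty$ and $E_j\subset B(p_j,1/\delta)$ with
$$\P(E_j)<(1-\delta)I_{k_0}(V(E_j)).$$
By Bishop's inequality we may assume that $V(E_j)\to v<\infty$. By Colding's theorem \cite{Col}, the volume measures converge to that of $\M^n_{k_0}$.

Suppose that $v>0$. Under measured Gromov--Hausdorff convergence with a lower Ricci bound, equibounded sets of bounded perimeter subconverge, with convergence of the volume and lower semicontinuity of the perimeter \cite[Section 3]{ABS}. The limit of the $E_j$ violates the isoperimetric inequality of $\M^n_{k_0}$.

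Suppose that $v=0$. Cavalletti and Mondino \cite{CM} proved that in a ball of almost Euclidean volume and almost non-negative Ricci curvature, the almost Euclidean isoperimetric inequality holds in a concentric ball of definite size. So there is $r>0$ such that $\P\ge(1-\delta/4)I_0(V)$ in all distant balls of radius $r$. Lemma \ref{cut}, with $k=0$, gives $\P(E_j)\ge(1-\delta/2)I_0(V(E_j))$ for large $j$. Since $I_{k_0}/I_0\to1$ at volume zero, this is again a contradiction. \qed

\subsection{Examples and the role of the assumptions}
Corollary \ref{cor}(a) applies in every dimension, with any finite number of ends and no rate of decay, to:
\begin{itemize}
\item asymptotically flat and ALE manifolds with $\Scal\ge0$ near infinity, including scalar-flat K\"ahler ALE metrics that are not Ricci-flat;
\item conformally compact asymptotically hyperbolic manifolds with $\Scal\ge-n(n-1)$ near infinity.
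\end{itemize}
In general these spaces do not satisfy the Ricci bound of \cite{MN,AFP}.

Neither assumption of Theorem \ref{main} can be omitted. The examples of Antonelli and Glaudo \cite{AG} have positive sectional curvature and no isoperimetric regions of small volume, so assumption 1 is needed. Asymptotically flat Cartan--Hadamard $3$-manifolds of negative curvature have no isoperimetric regions at all; see \cite{AFP,AFNP}. Thus assumption 2 cannot even be relaxed to $\liminf_{p\to\infty}\Scal_g(p)\ge n(n-1)k_0$.

\medskip\noindent{\bf Open Problem.} Does existence for all volumes persist if the limits at infinity are allowed to be non-simply connected manifolds of constant curvature $k_0$? In that case assumption 1 fails for large volumes.

\begin{thebibliography}{99}\small
\bibitem{ABS} L. Ambrosio, E. Bru\`e, D. Semola, \emph{Rigidity of the 1-Bakry--\'Emery inequality and sets of finite perimeter in RCD spaces}, Geom. Funct. Anal. 29 (2019).
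\bibitem{AFNP} G. Antonelli, M. Fogagnolo, S. Nardulli, M. Pozzetta, \emph{Positive mass and isoperimetry for continuous metrics with nonnegative scalar curvature}, arXiv:2403.15972.
\bibitem{AFP} G. Antonelli, M. Fogagnolo, M. Pozzetta, \emph{The isoperimetric problem on Riemannian manifolds via Gromov--Hausdorff asymptotic analysis}, arXiv:2101.12711.
\bibitem{AG} G. Antonelli, F. Glaudo, \emph{Nonexistence of isoperimetric sets in spaces of positive curvature}, arXiv:2306.13052.
\bibitem{Bam} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).
\bibitem{Bes} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem{Bray} H. Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, thesis, Stanford, 1997.
\bibitem{CCE} A. Carlotto, O. Chodosh, M. Eichmair, \emph{Effective versions of the positive mass theorem}, Invent. Math. 206 (2016).
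\bibitem{CM} F. Cavalletti, A. Mondino, \emph{Almost Euclidean isoperimetric inequalities in spaces satisfying local Ricci curvature lower bounds}, Int. Math. Res. Not. (2020).
\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).
\bibitem{Ch1} L. Cheng, \emph{Pseudolocality theorems of Ricci flows on incomplete manifolds}, arXiv:2210.15397.
\bibitem{Ch2} L. Cheng, \emph{The power series expansions of logarithmic Sobolev, $\mathcal W$-functionals and scalar curvature rigidity}, arXiv:2409.06117.
\bibitem{Cho} O. Chodosh, \emph{Large isoperimetric regions in asymptotically hyperbolic manifolds}, arXiv:1403.6108.
\bibitem{Col} T. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).
\bibitem{EM} M. Eichmair, J. Metzger, \emph{Unique isoperimetric foliations of asymptotically flat manifolds in all dimensions}, Invent. Math. 194 (2013).
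\bibitem{Ham} R. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995).
\bibitem{He} F. He, \emph{Existence and applications of Ricci flows via pseudolocality}, arXiv:1610.01735.
\bibitem{LT} M.-C. Lee, L.-F. Tam, \emph{Some local maximum principles along Ricci flow}, arXiv:2005.03189.
\bibitem{MN} A. Mondino, S. Nardulli, \emph{Existence of isoperimetric regions in non-compact Riemannian manifolds under Ricci or scalar curvature conditions}, arXiv:1210.0567.
\bibitem{MJ} F. Morgan, D. Johnson, \emph{Some sharp isoperimetric theorems for Riemannian manifolds}, Indiana Univ. Math. J. 49 (2000).
\bibitem{Nar} S. Nardulli, \emph{The isoperimetric profile of a smooth Riemannian manifold for small volumes}, Ann. Global Anal. Geom. 36 (2009).
\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
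\bibitem{RR} M. Ritor\'e, C. Rosales, \emph{Existence and characterization of regions minimizing perimeter under a volume constraint inside Euclidean cones}, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{ShiW} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem{ShiY} Y. Shi, \emph{The isoperimetric inequality on asymptotically flat manifolds with nonnegative scalar curvature}, Int. Math. Res. Not. (2016).
\bibitem{ST} M. Simon, P. Topping, \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. 122 (2022).
\end{thebibliography}
\end{document}
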